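\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}
\def\PP{\mathbb P}\def\DD{\mathbb D}\def\WW{\mathbb W}
\def\O{\mathcal O}\def\E{\mathcal E}\def\U{\mathcal U}
\def\B{\mathcal B}\def\G{\mathcal G}
\def\ee{\mathfrak e}\def\rr{\mathfrak r}\def\so{\mathfrak{so}}
\def\CH{\operatorname{CH}}\def\ch{\operatorname{ch}}\def\NS{\operatorname{NS}}
\def\Pic{\operatorname{Pic}}\def\Hom{\operatorname{Hom}}\def\Ext{\operatorname{Ext}}
\def\Sym{\operatorname{Sym}}\def\Def{\operatorname{Def}}\def\Spec{\operatorname{Spec}}
\newcommand{\step}[2]{\medskip\noindent{\em STEP #1: #2}\par}

\begin{document}
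\title[Constant cycle surfaces in IHS fourfolds]{Constant cycle surfaces in irreducible holomorphic symplectic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Voisin's conjecture on coisotropic subvarieties with constant cycle fibres is proved for polarized fourfolds of $K3^{[2]}$ type in two thirds of all degrees. It follows for every projective fourfold of this type with Picard number at least two. No projective model is used. We prove a cancellation theorem for constant cycle Lagrangians, which turns their existence into the vanishing of a class in a Witt group. We then kill this class using Lazarsfeld--Mukai bundles, triality, and a singular symplectic variety of dimension twenty.
\end{abstract}
\maketitle

\section{Introduction}

The zero-cycles of a projective irreducible holomorphic symplectic (IHS) manifold are expected to be organised by its {\it constant cycle subvarieties}, that is, those whose points are all rationally equivalent in the ambient manifold. Let $\mathbb S_r(X)$ be the set of points of $X$ whose orbit under rational equivalence has dimension at least $r$. Voisin proved that it has codimension at least $r$, and made the following prediction.

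\begin{conjecture}[{\cite[Conj.~0.4]{Vo}}]\label{conj}
If $X$ is a projective IHS manifold of dimension $2n$, then $\dim\mathbb S_r(X)=2n-r$ for $0\le r\le n$.
\end{conjecture}

Knutsen, Lelli-Chiesa and Mongardi \cite{KLM} constructed many components of these sets in Hilbert schemes and generalised Kummer manifolds by Brill--Noether theory. The conjecture is known for those varieties \cite{Vo,Li2} and for moduli spaces of stable objects on $K3$ surfaces \cite{SYZ}; see \cite{Maz} for twisted sheaves. The case $r=n$ holds in the presence of a Lagrangian fibration \cite{Li1}. None of these results applies in Picard number one. There, the known cases belong to a few families with an explicit geometric model, such as varieties of lines of cubic fourfolds \cite{Vo,Hua} and double EPW sextics \cite{Zh}.

For fourfolds of $K3^{[2]}$ type, the case $r=1$ is due to Charles, Mongardi and Pacienza \cite{CMP}, who deformed rational curves from Hilbert schemes. What remains is to find one constant cycle surface. The obvious such surfaces in $S^{[2]}$, built from rational curves on $S$, do not survive in Picard number one. Our main result is the following, where $q$ is the Beauville--Bogomolov form.

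\begin{thm}[cf. \S\ref{sec:end}]\label{main}
Let $X$ be a fourfold of $K3^{[2]}$ type with an ample class $h$ such that $q(h)=2d$. Assume that the squarefree part of $d$ is neither $1$ nor congruent to $3$ modulo $4$. Then $X$ contains a constant cycle surface, and Conjecture~\ref{conj} holds for $X$.
\end{thm}

These integers $d=2,5,6,8,10,13,14,17,\dots$ have density $2/3$, and each gives a locally complete family of dimension $20$.

\begin{cor}\label{rho2}
Conjecture~\ref{conj} holds for every projective fourfold of $K3^{[2]}$ type with Picard number at least two.
\end{cor}

We do not settle the conjecture for the fourfolds of Picard number one in the remaining degrees.

The proof goes as follows. We consider IHS manifolds $W$ with a map $\ell\colon W\to\CH^2(X)$ induced by a cycle. They generate a Witt group $\WW(X)$, in which a product is declared trivial when the sum of its maps is constant on a Lagrangian subvariety. The first step shows that this group detects actual subvarieties.

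\begin{thm}[cf. Theorem~\ref{cancel}]
A product whose class in $\WW(X)$ vanishes contains a Lagrangian subvariety on which the sum of the maps is constant.
\end{thm}

Markman's sheaf on $X\times X$ gives a class $[X]\in\WW(X)$. From tensor products of two Lazarsfeld--Mukai bundles we obtain a relation which reads $[X']=2[X]$ up to $2$-torsion, where $X'$ is a fourfold isogenous to $X$. Triality for $\so_8$ makes the roles of $X$ and $X'$ symmetric, so that also $[X]=2[X']$. The precise outcome is $24[X]=0$. Finally, we show that $[X,\ell]$ can be multiplied by $2$ and by $3$ simply by rescaling $\ell$ (Theorem~\ref{divide}). Rescaling does not change the fibres of $\ell$, and the surface follows.

We rely on Addington's functor \cite{Ad}, and on ideas of Markman and Mehrotra on deforming it \cite{MaBB,MM}. We also use Markman's bundles realising isogenies \cite{MaR}, and Markman's formula for the diagonal \cite{MaG} in the manner of Marian and Zhao \cite{MZ}.

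The paper is organised as follows. Section~\ref{sec:cancel} proves the cancellation theorem. In Section~\ref{sec:def} we deform moduli spaces of objects together with $S^{[2]}$, and use the rational curves of \cite{KLM} to study $\ell$. Section~\ref{sec:div} treats multiplication by $2$ and $3$, and Section~\ref{sec:tri} the relation between $X$ and $X'$. The main results are proved in Section~\ref{sec:end}.

We work over $\CC$. Chow groups have rational coefficients, which is harmless by Roitman's theorem. A polarized manifold is {\it very general} if it is generic over $\overline\QQ$ in its moduli space. The exceptional divisor of $S^{[n]}$ has class $2\ee$, and $\rr$ is the class of its general fibre. A pencil of degree $k$ on a smooth curve $G\subset S$ of genus $g$ defines a rational curve of class $G-(g+k-1)\rr$ \cite[Lemma~4.3]{KLM}.

\section{A cancellation theorem for constant cycle Lagrangians}\label{sec:cancel}

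Let $X$ be a projective IHS fourfold with symplectic form $\omega$, and let $W$ be smooth and projective. We regard a cycle $\ell\in\CH^2(W\times X)$ as a map $W\to\CH^2(X)$. Its fibres are countable unions of closed subsets. Its transpose is a map $\ell^t\colon X\to\CH^2(W)$. Its K\"unneth component in $H^2\otimes H^2$ gives, via $q$, a map $\ell^*\colon H^2(X)\to H^2(W)$.

\begin{lemma}\label{BS}
If $\ell$ is constant, then $\ell^t$ is constant and $\ell^*\omega=0$.
\end{lemma}
\begin{proof}
By \cite{BS}, up to a cycle pulled back from $X$, the cycle $\ell$ comes from a divisor class on $Y\times X$, where $Y$ resolves a divisor of $W$. As $H^1(X)=0$, this class is a sum of pullbacks from the factors.
\end{proof}

Hence, if $\ell^*\omega$ is symplectic, the fibres of $\ell$ have dimension at most $\frac12\dim W$. We call this the {\it isotropy bound}. For the rest of this section $(X,h)$ is very general of $K3^{[2]}$ type, so that $T:=h^\perp\subset H^2(X,\QQ)$ is a simple Hodge structure.

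\begin{defn}
A manifold is {\it admissible} if it is a very general deformation of a pair $(S^{[n]},H-2k\rr)$, where $(S,H)$ is a polarized $K3$ surface, $n\ge2$, and either $k=0$, or $k>0$, $H^2=2$ and $n\ge k^2+2$.

A {\it block} is a pair $(W,\ell)$ with $W$ admissible and $\ell^*\omega\ne0$. A product of blocks $\prod(W_i,\ell_i)$ is {\it null} if $\sum\ell_i$ is constant on a subvariety of half its dimension. The group $\WW(X)$ is the free abelian group on blocks, modulo the relations $\sum[W_i,\ell_i]=0$ given by null products.
\end{defn}

To prove that a product is null, it is enough to find an analytic germ of such a subvariety. The diagonal shows that $[W,-\ell]=-[W,\ell]$. Relations remain valid if all maps are multiplied by the same nonzero rational number.

The following moving result is the basis of cancellation. Its proof glues rational curves as Bogomolov and Mumford did, with the rigid chains of Li and Liedtke \cite{LL}.

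\begin{prop}\label{move}
Let $W$ be admissible of dimension $2n$, and let $\Gamma\subset W\times W$ be a subvariety of dimension $2n$. Assume that $\int_\Gamma x_1^n\otimes x_2^n\neq0$ for some isotropic classes $x_1,x_2\in H^2(W,\RR)$. Then $\Gamma$ contains a pair of rationally equivalent points.
\end{prop}

\begin{proof}
Suppose that it does not.

\step{I}{Specialization to a Hilbert scheme.}
Let $H^2=2e$, and consider $K3$ surfaces with
\[
\NS(S)=\ZZ H\oplus\langle-2ea^2\rangle\oplus\langle-2eb\rangle,\qquad 3\mid a,\quad 3\mid b.
\]
As $a$ and $b$ vary, these are Zariski dense in the moduli space. We may therefore choose $S$ with an integral nodal rational curve $C\in|H|$ \cite{Ch}. The lattice is isotropic and does not represent $-2$. So $\operatorname{Aut}(S)$ has finite index in its orthogonal group, and $S$ has infinitely many genus one fibrations. Each has an automorphism of infinite order acting by translations on the fibres.

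Let $h_W$ be the polarization of $W$. Since $W$ is very general, the intersection numbers of $\Gamma$ with classes of degree two are invariant under $SO(h_W^\perp)$. For isotropic $x_1,x_2$, the given integral is thus $q(x_1,h_W)^nq(x_2,h_W)^n$ times a nonzero polynomial in
\[
q(x_1,x_2)\big/\big(q(x_1,h_W)\,q(x_2,h_W)\big).
\]
Choose two fibre classes $f,f'$ on $S$ for which it does not vanish, and let $\tau,\tau'$ be corresponding translations.

Let $\mathcal W\to U$ be the local deformation of $S^{[n]}$ keeping $H-2k\rr$ algebraic. Conjugating $\Gamma$ by automorphisms of $\CC$, we find $t_i\to0$ and subvarieties $\Gamma_i\subset W_{t_i}^2$ with the same intersection numbers and no rationally equivalent pair. Their volumes are bounded, so a subsequence converges to a cycle $\Gamma_0$. Some component of $\Gamma_0$ has positive degree on $f^n\otimes f'^n$, hence dominates $\Sym^n\PP^1\times\Sym^n\PP^1$.

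\step{II}{Trees of rational curves.}
Set $C_i:=\tau^iC$ and $K:=10n^2$. Call a fibre of $f$ {\it good} if it is smooth, transversal to $C$, and disjoint from $C\cap C_i$ for $0<|i|\le K$. A point of a good fibre lies on at most one of any $K$ consecutive curves $C_i$.

We claim that there is a dense open set $\Omega\subset(\PP^1)^{n-1}$ with the following property. Let $\xi$ be a tuple of $n-1$ points of $\bigcup C_i$ lying over $\Omega$. Let $A,A'$ be two of the $C_i$ that miss $\xi$, and let $a\in A$, $a'\in A'$ lie on good fibres. Then there is an analytic germ $\mathcal R\to\mathcal W\times_U\mathcal W$ of dimension at least $\dim U+2n$, parametrizing pairs joined by rational curves, whose central fibre is the germ at $(a+\xi,a'+\xi)$ of
\begin{equation}\label{link}
\{(u+\zeta,\ u'+\zeta)\mid u\in A,\ u'\in A',\ \zeta\in S^{n-1}\}.
\end{equation}

We use four kinds of rational curves in $S^{[n]}$, in each of which the points not mentioned are kept fixed:
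\begin{itemize}
\item {\it handles} $G+\zeta$, of class $G$, with $G\subset S$ a rational curve missing $\zeta$;
\item {\it bridges}, of class $f-2\rr$, given by a $g^1_2$ on a smooth fibre;
\item {\it tails}, of class $\rr$, which are fibres of the Hilbert--Chow morphism;
\item if $k>0$, {\it teeth}, of class $kH-(2k^2+2)\rr$, given by a general $g^1_{k^2+2}$ on a general curve of $|kH|$.
\end{itemize}
Each moves in a family of dimension exactly $2n-2$. For teeth this holds because they rule a divisor \cite[Thm.~4.4]{AV}.

Among the singular fibres and the images of $C$ under automorphisms, choose curves $G_1,\dots,G_r\neq C$ whose classes span a cone containing $H$ in its interior and generate a group containing $f$ and all $C_i$. For general $\zeta$, the curves $C$ and $G_j$ miss $\zeta$. Moreover, if $k>0$, the curve of $|kH|$ through the first $k^2+1$ points of $\zeta$ meets $C$ transversally at $2k$ points outside the $G_j$. This gives $2k$ teeth meeting $C+\zeta$. Some product $\prod C_{s_j}$ meets this open set of tuples $\zeta$. Choose $\Omega$ so that its points correspond to distinct good fibres and all points of $\prod C_{s_j}$ over $\Omega$ lie in that open set.

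If $y\in\zeta$, a bridge on the fibre through $y$ joins $C_i+\zeta$ to $C_{i-l}+\zeta'$, where $\zeta'$ is obtained by replacing $y$ with $\tau^ly$. Handles over the same $\zeta$ meet, as the $C_i$ are ample. So a chain of handles and bridges joins $A+\xi$ to $C+\xi^*$, for some $\xi^*\in\prod C_{s_j}$ over $\Omega$. At each stage, at most $2n$ out of $K$ consecutive indices are forbidden by the disjointness conditions. We can therefore give adjacent handles distinct indices differing by at most $K$, so that they meet off the good fibres. Only the last junction, with $C+\xi^*$, is exempt, and we make it between two handles carrying no bridge. In the same way, undoing the translations, join $C+\xi^*$ to $A'+\xi$. Attach two tails to each bridge, so that the total class lies in $\NS(S)$.

Connect the two chains by a chain of copies of $C+\xi^*$, consecutive copies being glued along different branches at a node of $C$. Attach copies of the $G_j+\xi^*$ to different members of it, so that the total class becomes $N_0H$ for some $N_0$. Where three handles meet, insert a contracted component. Finally, insert $N_0$ further copies of $C+\xi^*$, each with its $2k$ teeth. The result is a genus zero stable map of class
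\[
2N_0(k^2+1)(H-2k\rr).
\]

At a node lying on a bridge or a tooth, the two tangent directions are not orthogonal for the symplectic form $\omega_0$. Such a node cannot be smoothed in $S^{[n]}$. Indeed, in Darboux coordinates the neck of a smoothing has the form $\varphi(z)=\sum_{i\ge0}a_iz^i+\sum_{i>0}b_i(\epsilon/z)^i$. Cutting the neck and capping off one side gives a cycle with algebraic class, on which $\omega_0$ integrates to zero. By Stokes' theorem this integral is a nonzero multiple of $\sum_{i>0}i\epsilon^i\omega_0(a_i,b_i)$, which is not zero for small $\epsilon\ne0$.

A connected union of handles deforms only by moving $\zeta$, since rational curves on $S$ are rigid and adjacent branches have different images. The incidence conditions determine each piece of the tree from the previous one, starting with $A+\zeta$. So the stable map moves in exactly $2n-2$ dimensions in $S^{[n]}$. Over the full Kuranishi space, which has dimension $\dim U+1$, it moves in at least $2n-3+\dim U+1$ dimensions, and all these deformations lie over $U$ (cf. \cite{Ra}). Marking two points gives $\mathcal R$.

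\step{III}{Choice of points.}
Let $\Pi_N:=C_{N+1}\times\dots\times C_{N+n}$, and define $\Pi'_N$ likewise using $\tau'$. Let $Y\subset S^n\times S^n$ be a $2n$-dimensional subvariety dominating $(\PP^1)^{2n}$ through $f$ and $f'$. We claim that, for all large $N$, it meets $\Pi_N\times\Pi'_N$ transversally at a point of any given dense Zariski open subset.

Near a general point, $Y$ is a graph $b\mapsto(y_j(b))$. Trivialize the fibres as real tori. Let $\beta_j(b_j)\in\RR^2$ be the coordinates of the translation, and let $\gamma_j(b)$ be those of the difference between $y_j(b)$ and a branch of $C$. The fibres of $\beta_j$ are complex analytic. It is not constant, since a monodromy invariant point of the torus is torsion. So it is generically a local diffeomorphism. We must solve
\[
\beta_j(b_j)-\gamma_j(b)/N_j\in\tfrac1{N_j}\ZZ^2,\qquad j=1,\dots,2n,
\]
where $N<N_j\le N+n$. For large $N$ the inverse function theorem gives a nondegenerate solution, proving the claim.

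Apply the claim first to the diagonal, obtaining a transversal point $z\in\Pi_{N'}\cap\Pi'_{N'}$. Then apply it to a lift of the component of $\Gamma_0$ found in Step~I, obtaining $(y,y')\in\Pi_N\times\Pi_N'$ on no other component. We may assume that all coordinates lie on good fibres and that the tuples $(y_1,\dots,y_{j-1},z_{j+1},\dots,z_n)$ lie over $\Omega$. We may also assume that these tuples miss $C_{N+j}$ and $C_{N'+j}$. Indeed, for large $N'$ the condition $y_i\notin C_{N'+j}$ is open and nonempty, and the conditions $z_i\notin C_{N+j}$ exclude a set of $N$ of density at most $n^2/K$. We arrange the same for $y'$ and $f'$.

\step{IV}{Conclusion.}
Compose $2n$ germs as in \eqref{link}, changing one coordinate at a time from $y$ to $z$ and then from $z$ to $y'$. Since $\mathcal W$ is smooth, the fibre product has dimension at least $\dim U+2n$. Since $\Pi_{N'}$ and $\Pi'_{N'}$ are transversal at $z$, its central fibre is the germ of $\Pi_N\times\Pi'_N$ at $(y,y')$. So it is equidimensional over $U$. Its isolated intersection with $\Gamma_0$ persists, and $\Gamma_i$ contains a pair joined by rational curves for $i\gg0$. This is a contradiction.
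\end{proof}

\begin{thm}\label{cancel}
A product of blocks whose class in $\WW(X)$ is zero is null.
\end{thm}
\begin{proof}
Such a product $Y$ becomes null after multiplication by finitely many factors $(W,\ell)\times(W,-\ell)$. It is enough to cancel one of them. Let $\dim W=2n$ and $\dim Y=2r$, and let $\Lambda\subset W\times W\times Y$ be a subvariety of dimension $2n+r$ on which the total map has constant value $c$.

Choose a nonzero real $(1,1)$-class $u\in T_\RR$. On each factor $(W_i,\ell_i)$, choose a positive multiple $h_i$ of the polarization such that $x_i:=h_i+\ell_i^*u$ is isotropic. Then $x_i$ is nef, because the K\"ahler cone of $W_i$ is its positive cone. Also $x_i^{n_i+1}=0$, where $2n_i=\dim W_i$. By Lemma~\ref{BS} and the simplicity of $T$, the class $\sum\ell_i^*u$ vanishes on a resolution of $\Lambda$. Thus $\int_\Lambda(\sum x_i)^{2n+r}>0$, that is, $\int_\Lambda\prod x_i^{n_i}>0$. By nefness, $\int_\Lambda x_1^nx_2^n\eta^r>0$ for a very ample class $\eta$ on $Y$.

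By Proposition~\ref{move}, the intersection of $\Lambda$ with $r$ general members of $|\eta|$ contains a point $(w,w',y)$ with $w$ rationally equivalent to $w'$. So the fibre over $c$ of the total map of $Y$ meets a very general linear section of codimension $r$. It therefore has dimension at least $r$.
\end{proof}

\section{Twisted complexes on deformations of $S^{[2]}$}\label{sec:def}

Fix $d\ge2$ and $m\ge1$. Let $S$ be a very general $K3$ surface with $\Pic S=\ZZ L$ and $L^2=2e$, where $e:=d+m^2$. On $X_0:=S^{[2]}$ set $h:=L-m\ee$, so that $q(h)=2d$. Consider the Mukai vectors
\[
v:=(1,0,-1),\qquad w:=(-m,L,-m),\qquad w_k:=w+kv .
\]
The lattice $N:=\langle v,w\rangle\simeq\langle2\rangle\oplus\langle2d\rangle$ is primitive, and $w_k^2+2=2n_k$ with $n_k:=d+1+k^2$. We use the results of Bayer and Macr\`i \cite{BM} on moduli spaces of stable objects.

\begin{lemma}\label{stab}
The class $h$ is ample. There is a stability condition $\sigma_1$ whose central charge is the orthogonal projection onto $N_\RR\simeq\CC$, with the following properties for $m\gg0$:
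\begin{itemize}
\item[(i)] for $k\le3$, the semistable objects of class $kv$ are, up to shift, the Gieseker semistable sheaves;
\item[(ii)] the stable objects with mass below a prescribed bound have class in $N$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider the central charges $\exp(zL)$ with $e|z|^2=1$ and $\epsilon:=-e\operatorname{Re}z\in(0,m]$. They correspond to the planes spanned by $v$ and $(-\epsilon,L,-\epsilon)$. For small $\epsilon$ they lie outside the largest wall for $kv$, hence in the Gieseker chamber. If the path meets a wall for $kv$, or becomes orthogonal to a $(-2)$-class, there is a class $a=(r,cL,s)\notin\QQ v$ with $a^2\ge-2$, $0\le(a,v)\le k$ and $2ec+\epsilon(r+s)=0$. Then $c\ne0$ and
\[
4ec^2+4dc^2<(r+s)^2=4ec^2+(a,v)^2-2a^2\le4ec^2+k^2+4 .
\]
For $k=1$ this is impossible, so the path ends at a stability condition $\sigma_1$ and $h$ is ample. For $k\le3$ it forces $c^2=1$ and $0<(r+s)^2-4m^2\le25$, which is impossible for $m\gg0$. For (ii), the component orthogonal to $N$ of a class outside $N$ has square at most $-e/2d$.
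\end{proof}

Let $\mathcal X\to U$ be a locally complete projective family deforming $(X_0,h)$. After an \'etale base change, the $\mu_2$-gerbe of square roots of $\O(\ee)$ extends to $\mathcal X$. Twisted complexes are taken with respect to this gerbe. They have rational Chern characters and are preserved by duality. Define a functor $\Psi$ from $D^b(S)$ to twisted complexes on $X_0$ by
\[
\Psi(F):=R\mathcal Hom_{S\times X_0/X_0}(\mathcal I,F\boxtimes\O)[1]\otimes\O(-\ee/2),
\]
where $\mathcal I$ is the universal ideal sheaf. Let $\DD F$ be the cone of $R\Gamma(F^\vee)\otimes\O_S\to F^\vee$.

\begin{lemma}\label{psi}
Let $F,F'\in D^b(S)$, and write $c_2=c_2(X_0)$.
\begin{itemize}
\item[(i)] If $F$ has class $kv+jw$, then
$\ch\Psi F=k\big(2-\tfrac1{12}c_2+\tfrac5{16}[\mathrm{pt}]\big)+jh\big(1-\tfrac1{120}c_2\big)$ in cohomology.
\item[(ii)] $\Ext^i(\Psi F,\Psi F')=\Ext^i(F,F')\oplus\overline\omega\cdot\Ext^{i-2}(F,F')$.
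\item[(iii)] If $F$ is stable with class in $N$, then $\Psi F$ is semiregular.
\item[(iv)] $(\Psi F)^\vee\simeq\Psi(\DD F)$, functorially.
\end{itemize}
\end{lemma}
\begin{proof}
Let $p\colon\mathrm{Bl}_\Delta(S\times S)\to X_0$ be the double cover. By Riemann--Roch,
\[
\ch\Psi F=\cosh(\ee/2)\,p_*\mathrm{pr}_1^*\ch F-\chi(F)\exp(-\ee/2).
\]
Together with $c_2=24\,p_*\mathrm{pr}_1^*[\mathrm{pt}]-3\ee^2$, this gives (i).

The semiregularity map with values in Hochschild homology is functorial. By the same formula, for $F$ as in (iii) it sends $\Ext^2(F,F)$ onto the line spanned by $\overline\omega(1-c_2/120)$. It sends $\overline\omega\cdot\mathrm{id}$ to $\overline\omega\ch\Psi F$. By (i), these two classes are independent.

By \cite{Ad}, the composition of $\Psi$ with its right adjoint is $\mathrm{id}\o\mathrm{id}[-2]$. The transformation $\overline\omega\colon\Psi\to\Psi[2]$ thus has components in $H\!H^2(S)$ and $H\!H^0(S)=\CC$. The second is nonzero by the independence just shown. This proves (ii) and (iii).

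For $\xi$ of length two, $R\Gamma(I_\xi^\vee)=\CC\oplus\CC[-1]$. The second summand gives a generator of the dualizing sheaf of $\xi$, so $\DD I_\xi\simeq I_\xi$. Serre duality now gives (iv) up to a line bundle, which is trivial by (i).
\end{proof}

By (i), the Chern characters remain of Hodge type over $U$. By the semiregularity theorem in Perry's form \cite[Thm.~1.1 and \S4]{Pe}, the stack $\mathfrak M\to U$ of twisted complexes without negative self-extensions is smooth at the objects in (iii).

Let $a\in N$ be primitive, and let $M_0(a)$ be the moduli space for an $a$-generic stability condition. By (ii), it is open in the space of simple twisted complexes on $X_0$. Distinct members of $M_0(a)$ have no nonzero morphisms between them, so by semicontinuity and compactness $M_0(a)$ has a Hausdorff neighbourhood in the relative moduli space. It therefore extends to a smooth proper family $M_t(a)$ over an analytic neighbourhood of $0$, which we again call $U$. We set
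\[
\ell\colon M_t(a)\to\CH^2(X_t),\qquad \ell(A):=-\ch_2(A).
\]
This map is induced by a cycle, and at $t=0$ the map $\ell^*$ is Mukai's isometry on $H^2(X_0)\cap N^\perp$, up to sign.

From now on $t$ is very general. We write $X=X_t$, $M(a)=M_t(a)$ and $[M(a)]=[M(a),\ell]$. Each $M(w_k)$ with $k\ge0$ is admissible. Indeed, on a $K3$ surface with $H^2=2$, the pair $(w_k,v)$ is isometric to $\big((1,0,1-n_k),(0,H,-2k)\big)$. This isometry extends to the Mukai lattices, and so gives a parallel transport operator up to sign \cite[\S9]{MaS}. The sign of $\rr$ can be changed by monodromy.

\begin{lemma}\label{diag}
There is an isomorphism $M(v)\simeq X$, $\U_x\leftrightarrow x$, for which $\U_x^\vee\simeq\U_x$, $\ell^t=\ell$, and the universal complex $\U$, normalized to have trivial determinant, satisfies $c_4(\U)=[\Delta]\in\CH^4(X\times X)$.
\end{lemma}
\begin{proof}
For $t=0$ the complex $\U$ is a rank two bundle off the diagonal. Near the diagonal it has the form $\O\xrightarrow{a}\O^4\xrightarrow{b}\O$, where both $a$ and $b$ generate the ideal of the diagonal. In the deformation, $a$ cuts out the graph of an isomorphism. Since $a$ is a regular sequence and $ba=0$, the entries of $b$ lie in the ideal of this graph, and hence generate it. The formula for $c_4$ is then \cite[Lemma~4]{MaG}, which holds in the Chow ring \cite{MZ}, applied on a Severi--Brauer variety splitting the twist.

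For $t=0$, both $\U_x^\vee$ and the restriction of $\U$ to the opposite slice through $x$ are isomorphic to $\U_x$, by Lemma~\ref{psi}(iv) and Serre duality. Their deformations thus belong to $M(v)$. They are singular at $x$, so they equal $\U_x$.
\end{proof}

We will use an elementary estimate. Let $\mathcal K$ be a perfect complex on a manifold $Y$ whose fibre at $y$ has no cohomology in degrees below $i$. A minimal local model shows that the space of pairs $(y',[\varphi])$, with $0\ne\varphi\in H^i(\mathcal K|_{y'})$, has dimension at least
\begin{equation}\label{est}
\dim Y+h^i(\mathcal K|_y)-h^{i+1}(\mathcal K|_y)-1
\end{equation}
at every point over $y$.

\begin{lemma}\label{vertex}
Define $M(w_k)$ and $M(w_{k+1})$ by one stability condition. Let $B\in M_0(w_k)$ and $C\in M_0(w_{k+1})$ lie in its heart, with $C$ of smaller phase. Assume that all nonzero maps $C\to B$ have semistable cone, and that one of these cones is $I_\xi[1]$. Then $[M(w_{k+1})]=[M(w_k)]+[X]$.
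\end{lemma}
\begin{proof}
Let $V\to U$ be the germ of the space of triples $(C',B',[\varphi\colon C'\to B'])$ at the given one. By \eqref{est} and Lemma~\ref{psi}(ii),
\[
\dim V-\dim U\ge2n_k+2n_{k+1}-(w_k,w_{k+1})-1=n_k+n_{k+1}+2 .
\]
Taking cones gives maps $V_t\to M_t(w_{k+1})\times M_t(w_k)\times X_t$, on whose images $\ell(C')-\ell(B')-\ell(x)=0$. They are quasi-finite. Indeed, the nef class of \cite[Lemma~3.3]{BM} for the family of cones over $\PP\Hom(C,B)$ has nonzero degree, because $C$ and $B$ have different phases; so the cone is not constant along any curve. By the isotropy bound, $V$ is equidimensional over $U$ with fibres of dimension $n_k+n_{k+1}+2$.
\end{proof}

Besides $\sigma_1$, we use the stability condition $\sigma_0$ with central charge $\exp(i\alpha L)$, $\alpha\gg0$ (cf. \cite{Ba}). Its heart is the tilt of $\mathrm{Coh}(S)$ at slope zero, and $\O_S[1]$ is a simple object of it. An object of the heart with $c_1=L$ is stable exactly when it has no nonzero subobject with $c_1=0$. Hence the following are stable:
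\begin{itemize}
\item[(a)] slope stable sheaves $F$ with $c_1=L$, possibly of rank zero, and their duals $F^\vee[1]$;
\item[(b)] subobjects with $c_1=L$ of stable objects with $c_1=L$;
\item[(c)] the cone of $V\otimes\O_S\to F$, for $F$ as in (a) and a subspace $V\subset H^0(F)$.
\end{itemize}

\begin{lemma}\label{low}
For the moduli spaces defined by $\sigma_0$, the class $\ch_3(A)\in\CH^3(X)$ is independent of $A\in M(w)$. If $m\le2$, then $2[M(w_2)]=4[X]$.
\end{lemma}
\begin{proof}
Let $B=F^\vee[1]\in M_0(w_k)$, with $F$ as in (a). A nonzero section of $F$ vanishing on $\xi$ gives a map $B\to I_\xi[1]$ that surjects onto $\O_S[1]$. It is surjective, as $I_\xi[1]$ has no quotient of finite length. By (b), Lemma~\ref{vertex} applies to its kernel.

Take $k=0$. The universal complex on $M_0(w)\times X_0$ has rank zero and is supported where $H^0(F\otimes I_\xi)\neq0$. This locus is a divisor or the whole space. One of its components dominates both factors, since otherwise $\ell^*\omega$ would vanish, as in Lemma~\ref{BS}. At its general point $F$ is locally free near $\xi$. So $[M(w_1)]=[M(w)]+[X]$, and we may choose the germ $V_t$ to dominate both $M(w)$ and $X$.

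The fibres of $V_t\to M(w_1)$ have positive dimension. They are not generically contracted in $M(w)$, for otherwise the spaces $\PP\Hom(C',B')$ would cover $X$ by rational curves. As $\ch_3(\U_x)=0$, they give a covering family of curves in $M(w)$ along which $\ch_3$ is constant. In Picard number one, chains of curves of a covering family connect general points \cite[IV.4.14]{Ko}. This proves the first claim.

Let $m\le2$. For $k=1$, the sheaf $F$ has rank at most one and $\chi(F)=2m$. So it has a section vanishing on some $\xi$, and $[M(w_2)]=[M(w_1)]+[X]$. For $k=0$, choose $F$ with $h^1(F)=0$: a general $I_Z(L)$ if $m=1$, and a Lazarsfeld--Mukai bundle if $m=2$. By (c), $\DD B[1]$ again lies in $M_0(w)$; this is O'Grady's reflection \cite{OG}. Thus $A\mapsto A^\vee[1]$ maps an open subset of $M(w)$ into $M(w)$. It changes the sign of $\ell$, so $2[M(w)]=0$.
\end{proof}

\begin{prop}\label{inverse}
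Assume that $X$ contains no constant cycle surface. Then it contains a prime uniruled divisor $D$ such that
\[
2d\,[x]-h^2\cdot\ell(x)\in\CH_0(X)
\]
is independent of $x\in D$.
\end{prop}
\begin{proof}
By \cite[Thm.~4.1]{KLM}, there is a nodal curve in $|L|$ whose normalization $\nu\colon\widetilde C\to S$ has genus $2m-1$ and carries a $g^1_2$, say $\lambda$, with no neutral node. The required inequality is $d+(m-1)^2+1\ge(m-1)^2$. By \cite[Prop.~4.6]{KLM}, the resulting rational curve in $X_0$ deforms to a two-dimensional family of curves $R\subset X$ of class $h$. If these covered only a surface, it would be a constant cycle surface. So they rule a divisor $D$.

The family of ideal sheaves over the original curve is the ideal of $\widetilde C\subset\PP^1\times S$. Twist it by $\O_{\PP^1}(m-1)$, push it to $S$ and shift by one. We get the cone of $\O_S^m\to\nu_*\lambda^{m-1}$, which lies in $M_0(w)$ by (c). The same construction on $R$ therefore gives some $A\in M(w)$. For $x\in R$, the pullback of $\U$ to $\PP^1\times X$ has Chern character
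\[
\ch(\U_x)-[\mathrm{pt}]\times\ch(A).
\]
Here $A$ has rank zero and $\ch_1(A)=h$. Taking the coefficient of $[\mathrm{pt}]$ in $c_4=\frac12\ch_2^2-6\ch_4$, we deduce from Lemma~\ref{diag} that
\[
[R]=h\cdot\ell(x)+6\ch_3(A).
\]
Multiply by $h$ and apply Lemma~\ref{low}.
\end{proof}

In the situation of Proposition~\ref{inverse}, let $P\in\CH^2(X\times X')$ define a block of $\WW(X')$, where $X'$ is any very general fourfold. The correspondence
\begin{equation}\label{phi}
\phi_P(\gamma):=P(h^2\cdot\gamma)/2d
\end{equation}
induces a homomorphism $\WW(X)\to\WW(X')$, and $\phi_P\circ\ell-P$ is constant on $D$. Pairs of points on the same curve $R$ form a fourfold in $X\times X$. Hence two maps whose difference is constant on $D$ define the same class. In particular,
\begin{equation}\label{transfer}
\phi_P[X,c\ell]=[X,cP]\qquad\text{for }c\in\QQ^*.
\end{equation}

\section{A symplectic variety of dimension twenty}\label{sec:div}

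The aim of this section is the following result.

\begin{thm}\label{divide}
Let $X$ be a very general fourfold of degree $2d$ and divisibility one, where $d$ is not a square. Then every block $(X,P)$ satisfies $[X,2P]=2[X,P]$ and $[X,3P]=3[X,P]$.
\end{thm}

Consider the $20$-dimensional moduli spaces of semistable sheaves of class $3v$, with $v^2=2$, on $K3$ surfaces with a generic polarization. They are locally factorial and singular in codimension six \cite{KLS}. They are connected by locally trivial projective families, their second cohomology is Hodge isometric to $v^\perp$, and $\int x^{20}=19!!\,q(x)^{10}$ \cite{PR1,PR2}.

Let $M$ be any variety connected to them by such families. It has closed strata $\Sigma_3\subset\Sigma_{21}\subset\Sigma_{111}$, of dimensions $4$, $8$ and $12$, corresponding to the sums $F^{\oplus3}$, $F^{\oplus2}\oplus F'$ and $F\oplus F'\oplus F''$ of sheaves of class $v$. The involution below is a Prym involution in the sense of \cite{MT,ASF}. A new symplectic variety of dimension twenty is reported in \cite[\S2.4]{BMS}, and we claim no novelty for $Z$ itself.

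\begin{lemma}\label{roof}
The variety $M$ has exactly one nontrivial automorphism $\tau$ acting trivially on $H^2$. Let $\pi\colon Z\to M/\tau$ be a $\QQ$-factorial terminalization.
\begin{itemize}
\item[(i)] It has a single exceptional divisor $E$, and $q(E)=-8$, where $q$ is normalized to extend the form of $M$.
\item[(ii)] Its fibres have dimension at least $8$ over $\Sigma_3$, and at least $6$ over $\Sigma_{21}$.
\end{itemize}
\end{lemma}
\begin{proof}
In a projective locally trivial family, automorphisms acting trivially on $H^2$ extend to nearby fibres by local Torelli, and to limits by Matsusaka--Mumford. Local trivializations can be made equivariant by averaging vector fields. So we may take $v=(0,H,0)$ on a very general double plane $(S,H)$, with covering involution $\iota$.

Set $\tau(F):=\iota^*\mathcal Ext^1(F,\O_S)$. This fixes all sheaves of class $v$, so it is symplectic. It preserves the fibration $M\to|3H|=\PP^{10}$ and an ample class, so it is trivial on $H^2$. Any other such automorphism preserves the discriminant, which is the dual variety of $S$. It therefore acts on $|3H|$ as $1$ or $\iota$. In the first case it is a translation by a torsion section. This section is zero, since the vanishing cycles generate the homology of a smooth curve in $|3H|$. This proves uniqueness.

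(i) The exceptional divisors correspond to the components of codimension two of the fixed locus. Two of them, $E_1$ and $E_2$, would be orthogonal with negative squares. For $\eta$ ample on $M$, Fujiki's relation would give $E_1^2E_2^2\eta^{16}\neq0$. So the two components would meet in the smooth locus of $M$, which is impossible.

One component is fibred over the $\PP^9$ of double covers of plane cubics, with Prym varieties of type $(1^8,2)$ as fibres. Let $f$ be the class of the fibration, so that $\eta$ restricts to $q(f,\eta)$ times the theta divisor. Compute on the double cover of $Z$, where $E/2$ is generically the exceptional divisor of the blow-up of this component. Fujiki's relation gives
\[
9!\,q(E/2)\,q(f,\eta)^9=(E/2)^2f^9\eta^9=-2\cdot9!\,q(f,\eta)^9,
\]
whence $q(E)=-8$.

(ii) Since $-E$ is relatively ample, $Z=\operatorname{Proj}\bigoplus_k\pi_*\O(-kE)$, and this can be computed locally. Let $V:=\mathfrak{sl}_3^2$, and let $\mathcal N:=\mu^{-1}(0)/\!/PGL_3$ be the symplectic reduction of $T^*V$. By formality \cite{BZ}, the germ of $M$ at $F^{\oplus3}$ is that of $\CC^4\times\mathcal N$. The involution acts on $\Ext^1(F^{\oplus3},F^{\oplus3})$ by transposing matrices. A filtered involution of the completed local ring is conjugate to its associated graded. So we may assume that $\tau$ is transposition on $\mathcal N$.

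By \cite{Te}, the invariants of $(x,y)\in V$ under conjugation and transposition form a polynomial ring. Its generators are the seven traces of monomials of degree two and three, together with $\operatorname{tr}[x,y]^2$. Write $\chi\colon V\to\CC^8$ for the quotient map. The anti-invariants are the multiples of $\delta:=\operatorname{tr}[x,y]^3$. Let $Q\subset V/\!/PGL_3$ be the smooth open set of irreducible pairs.

The open set $T^*Q\subset\mathcal N$ has complement of codimension at least two. Indeed, $\mu^{-1}(0)$ has dimension $24$, reducible pairs form a set of dimension $14$, and pairs together with a nonzero commuting element of $\mathfrak{sl}_3$ form one of dimension $13$. So the part of $\mu^{-1}(0)$ over reducible pairs has dimension at most $22$.

Moreover, $T^*Q$ meets every fixed component of codimension two. Indeed, a fixed irreducible quadruple is conjugate to a symmetric one. Symmetric quadruples with $\mu=0$ form a set all of whose components have dimension at least $17$, and the same count for $\so_3$ shows that its part over reducible pairs has dimension at most $16$.

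The affine chart of $Z$ defined by the section $\delta^2$ of $\O(-E)$ can thus be computed over $T^*Q$. There the fixed locus is $\delta=p_\delta=0$, where $p_\delta$ is the momentum conjugate to $\delta$. The chart has coordinates $\delta^2$ and $p_\delta/2\delta$ in the transversal directions, so it is $T^*(Q/\tau)$. The complement of $Q/\tau$ in $\CC^8$ has codimension three. Hence the whole chart is $T^*\CC^8$, and its map to $\mathcal N/\tau$ is
\[
(\chi(p),\xi)\longmapsto(p,d\chi_p^*\xi).
\]
We have $d\chi_0=0$. If $p$ has stabilizer $GL_2$, then $d\chi_p$ has rank at most $\dim V^{GL_2}=2$. So the fibres over these points $(p,0)$ have dimension at least $8$ and $6$, respectively. The natural action of $Sp_4$ on $\mathcal N$ is transitive on the second stratum, and (ii) follows.
\end{proof}

We now move these fibres out of the exceptional locus, using limits of graphs as in \cite{Hu}.

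\begin{prop}\label{orbits}
Assume that $M$ has Picard number one, with an ample class $h$ such that $q(h)/2$ is not a square. For $p\in\Sigma_3$ (resp.\ $p\in\Sigma_{21}$), the set of $y\in M$ with $[y]+[\tau y]=2[p]$ in $\CH_0(M)$ has dimension at least $8$ (resp.\ $6$).
\end{prop}
\begin{proof}
By Lemma~\ref{roof}(i), $\NS(Z)_\QQ=\langle h,E\rangle$ is indefinite and anisotropic. So $H^2(Z,\ZZ)$ has an isometry $g$ of infinite order that is trivial on the transcendental lattice. By \cite[Thm.~1.1]{BL}, the monodromy group of $Z$ has finite index, and marked deformations in one component with equal periods are bimeromorphic. Replace $g$ by a power that is a monodromy operator and preserves the positive cone.

Choose an ample class $\eta$ whose reflection is not integral, and a very general one-parameter deformation $\mathcal Z$ of $(Z,\eta)$. Let $\mathcal Z'$ be the deformation of $Z$ whose periods are the images under $g$ of those of $\mathcal Z$. Very general corresponding fibres are birational, terminal and of Picard number one, hence isomorphic. By the choice of $\eta$, the isomorphisms induce $g$. As in the proof of \cite[Thm.~6.14]{BL}, after base change they form a bimeromorphic map $\mathcal Z\dashrightarrow\mathcal Z'$. Let $\Gamma\subset Z\times Z$ be the central fibre of the closure of its graph.

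Since $Z$ is not uniruled, $\Gamma$ contains the graph of a birational self-map $\varphi$. The map $\mathcal Z\dashrightarrow\mathcal Z'$ is resolved by a blow-up of the klt space $\mathcal Z$, so the sets $\Gamma(z)$ are rationally chain connected \cite[Cor.~1.5]{HM}. Thus every point of $\Gamma(z)$ has class $\varphi_*[z]$ in $\CH_0(Z)$. The class $h$ spans one of the two extremal rays of the movable cone, so $\varphi^2$ fixes it. Then $\varphi^2$ is a polarized automorphism of $M/\tau$, and $\varphi$ has finite order $j$. Hence all points of the iterate $\Gamma^j(z)$ are rationally equivalent to $z$.

Locally trivial families are topologically trivial. So if a homology class $\alpha$ is supported on a subvariety $Y\subset Z$, its transport through the nearby isomorphisms is supported in any given neighbourhood of $\Gamma(Y)$. Therefore $x^r|_Y\ne0$ implies $(gx)^r|_{\Gamma(Y)}\neq0$ for $x\in H^2(Z)$. Take for $Y$ the fibre of $\pi$ over $p$, and let $r=8$ or $6$. The class $g^{-j}h$ has a nonzero coefficient on $E$, so it is ample or anti-ample on $Y$. We conclude that $h^r$ is nonzero on $\Gamma^j(Y)$. So $\pi(\Gamma^j(Y))$ has dimension at least $r$, and its preimage in $M$ is as required.
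\end{proof}

\begin{proof}[Proof of Theorem~\ref{divide}]
If $X$ contains a constant cycle surface, all the classes vanish. Otherwise, by \eqref{transfer}, it suffices to treat $P=\ell$. The statement is invariant under automorphisms of $\CC$, so we may use the construction of \S\ref{sec:def} with any $m$. We take $m\gg0$ and the stability condition $\sigma_1$, normalized so that $v$ has phase $0$ and $w$ has phase $1/2$.

\step{I}{Extensions.}
By Lemma~\ref{stab}(ii), the classes $w_k$ have minimal positive imaginary part among the objects that occur below. So an object of class $w_k$ with phases in $[0,1)$ is stable exactly when it has no quotient of phase $0$. Also, a nonzero map between two such stable objects is surjective, with kernel of phase $0$. Lemma~\ref{vertex} applies to nonsplit extensions by $I_\xi$ and gives
\begin{equation}\label{three}
[M(w_7)]-[M(w_4)]=3[X].
\end{equation}

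A general $B\in M_0(w_4)$ receives no nonzero map from a stable $F$ of class $kv$ with $k\le3$. Indeed, the cokernel would be stable, and by the isotropy bound such triples move in at most $k^2+1+n_4+n_{4-k}<2n_4$ dimensions. So $\Ext^1(B,F)$ has dimension $24$ for every semistable $F$ of class $3v$. The extension is stable unless its class dies in a stable quotient of $F$, a condition of codimension at least six. A stable extension $C$ satisfies $\Hom(C,B)=\CC$.

\step{II}{Deformation of the singular moduli space $M_0:=M_0(3v)$.}
Extend $B$ to a section $B_t$, and let $V_t\subset M_t(w_7)$ be the locus where $\Hom(C,B_t)\ne0$. By Step~I, $V_0$ has the dimension $43$ predicted by \eqref{est}. So $V\to U$ is a flat and proper local complete intersection. Taking kernels defines a morphism $V_0\to M_0$.

Let $[\Spec R/G]$ be an \'etale chart of $\mathfrak M$ at a polystable sheaf $F$ of class $3v$, with $G=\operatorname{Aut}F$ \cite{AHR}. By Lemma~\ref{psi}(ii), its central fibre is a chart for the stack of sheaves on $S$. Near the fibre over $F$, the space $V$ is the GIT quotient of the vector bundle $\Ext^1(B_t,-)$ over $\Spec R$ for the determinant character. Hence $R$ is flat over $U$ and Cohen--Macaulay. Since the unstable locus has codimension at least two, the functions on this quotient are those on $\Spec R^G$. So the germs $\Spec R^G$ glue to a flat proper deformation $M_t$ of $M_0$, with surjections $V_t\to M_t$. It is locally trivial by Namikawa's theorem \cite{Na}.

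The map $-\ch_2$ of the kernel is constant on the fibres of $V_t\to M_t$, because points of one fibre specialize to a common object along affine lines. So it induces $\ell\colon\CH_0(M_t)\to\CH^2(X)$. The identification of $H^2(M_t)$ with $v^\perp$ embeds $T$ as a Hodge substructure, as one checks on $V_t$. Hence the family is projective and $M_t$ has Picard number one, with an ample class of square $2d$.

Direct sums define a finite, generically injective map $j\colon\Sym^3X\to M_t$, with $\ell\circ j=\sum\ell(x_i)$. Its image is $\Sigma_{111}$. To see this, take $F$ with three distinct summands. The invariants of $\Ext^1(F,F)$ have $12+12+16$ minimal generators, of degrees $1$, $2$ and $3$. The ring $R$ is cut out by two invariant equations, since this holds for $t=0$. So $M_t$ has embedding dimension at least $38$ at the nearby direct sums. The larger strata through $F$ have embedding dimensions $20$ and $29$. Thus $j$ is the normalization of $\Sigma_{111}$, and by local triviality it maps the diagonals onto $\Sigma_{21}$ and $\Sigma_3$.

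Duality on $X$ fixes the objects $\U_{x_1}\oplus\U_{x_2}\oplus\U_{x_3}$, so it induces a birational involution of $M_t$. It is regular, as $M_t$ is terminal of Picard number one. It preserves $\ell$, hence acts trivially on $H^2$. It is nontrivial, because it exchanges the two cyclic orders among the cubic generators above. By Lemma~\ref{roof} it is $\tau$, so $\ell\circ\tau=\ell$.

\step{III}{Conclusion.}
By Proposition~\ref{orbits}, the loci
\[
\{\ell(F)=3\ell(x)\}\subset M_t\times X,\qquad
\{\ell(F)=2\ell(x)+\ell(x')\}\subset M_t\times X^2
\]
have dimension at least $12$ and $14$. Let $B_t$ vary in an open subset of $M(w_4)$, and take preimages in $V_t$. The fibres of $V_t\to M_t$ have dimension at least $23$, and $2n_4+23=n_4+n_7-10$. We obtain germs of half dimension in $M(w_7)\times M(w_4)\times X$ and in $M(w_7)\times M(w_4)\times X^2$. They show that
\[
[M(w_7)]-[M(w_4)]=[X,3\ell]=[X,2\ell]+[X,\ell].
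\]
Compare with \eqref{three}.
\end{proof}

\section{Lazarsfeld--Mukai bundles and triality}\label{sec:tri}

Let $d\ge2$ with $d\not\equiv3\pmod4$. In \S\ref{sec:def} take $m=1$ if $d$ is odd and $m=2$ if $d$ is even, and use $\sigma_0$. Then $L^2=4s$ with $s\ge3$, and $s$ is even exactly when $4\mid d$.

Let $S'$ be the $K3$ surface parametrizing the stable bundles of class $(2,L,s)$. Its general points are the Lazarsfeld--Mukai bundles of the pencils $g^1_{s+2}$ on smooth curves in $|L|$. Let $\E$ be the universal bundle, twisted if $s$ is even, and let $L'$ be the ample generator of $\Pic S'$. We recall three facts from \cite{Mu}. The class $\ch_2(\E\otimes\det\E^{-1/2})$ induces an isometry $H^2(S,\QQ)\to H^2(S',\QQ)$. If $s$ is even, then $L'^2=s$. If $s$ is odd, then $L'^2=4s$, and up to twist $\E$ exhibits $S$ as the moduli space of class $(2,L',s)$ on $S'$.

Set $X_0':=S'^{[2]}$, with double cover $p'$. Define $h':=L'-m\ee'$ if $s$ is odd, and $h':=L'-\ee'$ if $s$ is even. Then $q(h')$ equals $2d$ or $2(d/4)$, respectively.

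For a general point $y=y_1+y_2$ of $X_0'$, write $\E_i:=\E_{y_i}$ and
\[
G:=\mathcal Hom(\E_1,\E_2).
\]
This is an orthogonal bundle of class $4v$ with $R\Gamma(G)=0$. It is simple, because the bundles $\mathrm{ad}\,\E_i$ are stable and not isomorphic. So $\G:=\Psi G=p_*\mathrm{pr}_1^*G\otimes\O(\ee/2)$ is a simple twisted bundle of rank eight. It is orthogonal by duality for $p$. By Lemma~\ref{psi}(ii),
\begin{equation}\label{KS}
H^1(\so(\G))=H^1(\so(G))=H^1(\mathrm{ad}\,\E_1)\oplus H^1(\mathrm{ad}\,\E_2)=T_yX_0'.
\end{equation}

\begin{lemma}\label{triality}
The bundles of Lie algebras $\so(\G)$ and $\so\big(p_*(\E_1\boxtimes\E_2)\big)$ are isomorphic.
\end{lemma}
\begin{proof}
Locally $p$ is given by $\widetilde R=R\oplus Rz$ with $z^2\in R$. Trivialize $\mathrm{pr}_1^*\E_1$ and $\mathrm{pr}_1^*\E_2$ with equal determinants. Both orthogonal bundles become $Y\otimes\CC^2$, where $Y=\widetilde R^2$ is a symplectic $R$-module of rank four. Up to scalars in $R$, their transition functions are $g\otimes k$ and $g\otimes\bar k$. Here $g,k\in SL_2(\widetilde R)$, and the bar denotes $z\mapsto-z$.

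Let $Y_5$ be the module of traceless self-adjoint endomorphisms of $Y$. Then
\[
\so(Y\otimes\CC^2)=\mathfrak{sp}(Y)\oplus\mathfrak{sl}_2\oplus(Y_5\otimes\mathfrak{sl}_2).
\]
The anticommutator of two elements of $Y_5$ is a scalar. So changing the sign of the last summand is an automorphism $\theta$. It fixes the Lie algebra of the first factor $SL_2(\widetilde R)$, which lies in $\mathfrak{sp}(Y)$. Multiplication by $z$ lies in $Y_5$, so $\theta$ acts on the Lie algebra of the second factor by the bar involution. Thus $\theta$ intertwines the two sets of transition functions.
\end{proof}

\begin{prop}\label{isogeny}
There are a locally complete deformation $(X_t',h')$, $t\in U$, and a family of bundles of Lie algebras $\mathfrak g_t$ on $X_t'\times X_t$, such that $\mathfrak g_0|_{y\times X_0}\simeq\so(\G)$. The cycle $P:=c_2(\mathfrak g_t)/6$ induces twice an isometry on $H^2$. If $s$ is odd, the construction is symmetric in $S$ and $S'$.
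\end{prop}
\begin{proof}
The diagonal involution splits $(p\times p')_*(\E\boxtimes\E)$ into two orthogonal bundles $E_\pm$ of rank eight, with forms valued in a line bundle. These are Markman's bundles \cite{MaR}; see also \cite[\S1.2]{MSY}. Each is the kernel of a derived equivalence, namely the conjugate of $\E\boxtimes\E$ by the McKay correspondence \cite{BKR}. This also holds for twisted $\E$, since the correspondence is local over $\Sym^2S'$. Hence
\[
h^1(\mathcal End\,E_\pm)=0,\qquad h^2(\mathcal End\,E_\pm)=\dim H\!H^2(X_0)=23 .
\]
The trace accounts for two of these dimensions. So $\mathfrak g_0:=\so(E_\pm)$ is rigid and $h^2(\mathfrak g_0)\le21$. It therefore deforms over a subspace of $\Def(X_0')\times\Def(X_0)$ of dimension at least $21$.

Restricting to the complement of the exceptional divisors, we see that the component of $P^*$ from $H^2(S)$ to $H^2(S')$ is twice an isometry. Along the deformation, $P^*$ is a morphism of Hodge structures, so the period of $X_t$ determines that of $X_t'$. The subspace is thus a graph over all of $\Def(X_0)$, and $P^*$ preserves the period quadrics. It follows that $P^*$ is twice an isometry, with $P^*\ee=\pm2\ee'$. By Riemann--Roch for $p\times p'$, this sign is opposite for $E_+$ and $E_-$. Choose the bundle for which $P^*h$ is proportional to $h'$. Lemma~\ref{triality} identifies its restriction to $y\times X_0$.
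\end{proof}

By \eqref{KS}, every orthogonal twisted bundle $\G'$ on $X_t$ close to $\G$ satisfies $\so(\G')\simeq\mathfrak g_t|_{y'\times X_t}$ for a point $y'\in X_t'$ depending holomorphically on $\G'$. In particular, $-\ch_2(\G')=P(y')$.

\begin{lemma}\label{lagr}
For suitable $y$, there is a surjection $\pi\colon G\to B$ with $B\in M_0(w_2)$, whose kernel is $\DD\pi\colon\DD B\to\DD G\simeq G$. Moreover, $[\pi]$ is isolated among the points of $\PP\Hom(G,B)$ with $\pi\circ\DD\pi=0$.
\end{lemma}
\begin{proof}
It suffices for the first claim to find $\pi$ with locally free kernel $A$, such that $h^0(B)=0$ and $\pi$ factors through an exact sequence
\begin{equation}\label{LM}
0\longrightarrow\O_S^{2m}\longrightarrow A^\vee\longrightarrow B\longrightarrow0
\end{equation}
via $G\simeq G^\vee\to A^\vee$. Indeed, $R\Gamma(B^\vee)=\CC^{2m}[-1]$ and $H^0(A)=0$, so the dual of \eqref{LM} identifies $A$ with $\DD B$. Both $A\to G$ and $\DD\pi$ extend $\pi^\vee$, and they agree because $H^0(G)=0$.

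\smallskip\noindent{\em Case $m=1$.}
Take general sections $s_i$ of $\E_i$, with disjoint reduced zero schemes $Z_i$ of length $s+2$. Contraction with $s_1\otimes s_2$ defines $\pi\colon G\to B:=I_{Z_1\cup Z_2}(L)$, and $B$ has class $(1,L,-3)=w_2$. The tensor product of the two Koszul sequences gives
\[
0\longrightarrow\O_S(-L)\longrightarrow A\longrightarrow I_{Z_1}\oplus I_{Z_2}\longrightarrow0 .
\]
Locally, $\O_S(-L)\to A\to\O_S^2$ is the sum of a Koszul complex and an isomorphism. So $A$ is locally free and the dual complex is \eqref{LM}.

For a fixed $C\in|L|$, the pairs $(\E_i,[s_i])$ with $Z_i\subset C$ reduced move in at most two dimensions. Indeed, their image in $S'$ is isotropic. For fixed $\E_i$, the section lies in a pencil with determinant $C$. There are finitely many such pencils, since stability makes $\mathrm{Gr}(2,H^0(\E_i))\to|L|$ a morphism, necessarily finite. So the choices with $h^0(B)>0$ depend on at most $(2s+1)+4$ parameters out of $2(s+3)$, and $h^0(B)=0$ in general.

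A nearby $\pi'$ with $\pi'\circ\DD\pi'=0$ is an isotropic section of $\E_1\otimes\E_2$. By stability it has the form $s_1'\otimes s_2'$, with $s_i'$ a section of $\E_i$ vanishing on $Z_i$. Hence $s_i'$ is proportional to $s_i$.

\smallskip\noindent{\em Case $m=2$.}
A general $C\in|L|$ has genus $2s+1$ and satisfies the Petri condition \cite{La}. So $W^1_{s+2}(C)$ is a curve and $H^0(K_C-2\lambda)=0$ for its points $\lambda$. Take nearby points $\lambda_1,\lambda_2$ with different Lazarsfeld--Mukai bundles
\[
0\longrightarrow V_i\otimes\O_S\longrightarrow\E_i\longrightarrow K_C-\lambda_i\longrightarrow0 .
\]
Then $B:=K_C-\lambda_1-\lambda_2$ has class $(0,L,-4)=w_2$ and no sections. Off $C$, the bundle $G$ agrees with $G':=\Hom(V_1,V_2)\otimes\O_S$, compatibly with the quadratic forms. If $z$ is a local equation of $C$, then in suitable frames
\[
G=\begin{pmatrix}\O&\O\\\O&\O\end{pmatrix},\qquad
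G'=\begin{pmatrix}\O&z^{-1}\O\\z\O&\O\end{pmatrix}.
\]
Put $A:=G\cap G'$. Then $G/A=B$ and $A^\vee=G+G'$, which gives \eqref{LM}.

A nearby $\pi'$ with $\pi'\circ\DD\pi'=0$ is an isotropic quotient line bundle of $G|_C$. It is thus a product of quotient line bundles of the $\E_i|_C$. These are rigid, because $H^0(K_C-2\lambda_i)=0$.
\end{proof}

\begin{thm}\label{relation}
For very general $t$, one has $2[X',P]=4[X,2\ell]$ in $\WW(X)$.
\end{thm}
\begin{proof}
Set $\B:=\Psi B$. Lemmas~\ref{psi}(iv) and~\ref{lagr} give a triangle
\[
\B^\vee\longrightarrow\G\longrightarrow\B\xrightarrow{\ \epsilon\ }\B^\vee[1]
\]
whose first two maps are dual to each other. As $\B$ is simple, they determine $\epsilon$ up to a scalar. Hence $\epsilon\in H^1(\mathcal K)$, where $\mathcal K$ is $\bigwedge^2\B^\vee$ or $\Sym^2\B^\vee$.

Since $\Hom(B,A)=0$, Lemma~\ref{psi}(ii) shows that $\mathcal K$ has cohomology only in degrees $1$ to $4$, with $h^1=h^3$ and $h^2=h^4$. It also gives $\chi(\B^\vee\otimes\B^\vee)=4d-16$. By Lemma~\ref{psi}(i) and $c_2^2=828$, the second Adams operation applied to $\B^\vee$ has Euler characteristic
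\[
2\int\big(2-\tfrac13c_2+5[\mathrm{pt}]\big)\big(1+\tfrac1{12}c_2+3[\mathrm{pt}]\big)=-24 .
\]
So $\chi(\bigwedge^2\B^\vee)=2d+4$ and $\chi(\Sym^2\B^\vee)=2d-20$. In either case, $h^2(\mathcal K)-h^1(\mathcal K)\le d+2$.

Let $V\to U$ be the germ of the space of pairs $(\B',[\epsilon'])$, with $\B'\in M_t(w_2)$ and $\epsilon'$ of the same symmetry as $\epsilon$. By \eqref{est},
\[
\dim V-\dim U\ge2n_2-(d+2)-1=n_2+2 .
\]
The extension $\G'$ defined by $\epsilon'$ is a simple self-dual bundle close to $\G$, hence orthogonal. We obtain maps $V_t\to M_t(w_2)\times X_t'$, on whose images $P(y')=2\ell(\B')$. They are quasi-finite by the last claim of Lemma~\ref{lagr}. By the isotropy bound, all fibres $V_t$ have dimension $n_2+2$. Therefore $[X',P]=[M(w_2),2\ell]$, and Lemma~\ref{low} concludes the proof.
\end{proof}

\section{Constant cycle surfaces}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{main}]
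We may assume that $h$ is primitive. Then it has divisibility one, since divisibility two forces $d\equiv3\pmod4$. The moduli space of such pairs is irreducible \cite{GHS}, and constant cycle surfaces specialize in smooth projective families. So we may take $X=X_t$ very general as in \S\ref{sec:tri}. We argue by induction on $d$, and suppose that $X$ contains no constant cycle surface. Let $D\subset X$ be as in Proposition~\ref{inverse}. Let $\overline Y$ be the projective surface in the Chow variety parametrizing its ruling.

\step{I}{The map $\ell$ is not constant on any surface, and $24[X]\neq0$.}
Suppose that $\ell$ has constant value $c$ on a surface $\Sigma$. A general hyperplane section of $\overline Y$ sweeps out a ruled surface $R\subset D$. Both $\Sigma$ and $R$ are Lagrangian, so $T$ restricts to zero on their resolutions. Hence Proposition~\ref{move} applies to $\Sigma\times R$, and $\ell$ takes the value $c$ on $R$. It follows that $\ell=c$ over a curve in $\overline Y$, hence on a surface contained in $D$. By Proposition~\ref{inverse} this is a constant cycle surface, contrary to our assumption.

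By Theorem~\ref{divide}, $24[X]=[X,24\ell]$. This is nonzero by Theorem~\ref{cancel}.

\step{II}{Reduction to the symmetric case.}
Theorems~\ref{relation} and~\ref{divide} give
\begin{equation}\label{one}
2[X',P]=8[X].
\end{equation}
If $4\mid d$, then $X'$ contains a constant cycle surface by induction. So $[X',P]=0$, contradicting Step~I.

Hence $s$ is odd, and $X'$ is very general of the same degree as $X$. In particular it contains no constant cycle surface, and it has its own $\ell'$ and $D'$. By the symmetry in Proposition~\ref{isogeny},
\begin{equation}\label{two}
2[X,P^t]=8[X',\ell']\quad\text{in }\WW(X').
\end{equation}
Let $\phi(\gamma):=P(h'^2\cdot\gamma)/2d$, as in \eqref{phi}.

\step{III}{The map $\phi\circ P^t-4\ell$ is constant on $D$.}
By \eqref{one} and Theorem~\ref{divide}, $[X',2P]=[X,8\ell]$. By Theorem~\ref{cancel}, the map $P(y)-4\ell(x)$ is constant on a fourfold $\Gamma\subset X\times X'$.

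The form $\omega$ does not vanish on $\Gamma$. Otherwise both projections of $\Gamma$ would be isotropic, and $\Gamma$ would be a product of surfaces, contrary to Step~I. So $\int_\Gamma\omega\overline\omega(h+h')^2>0$. The two symplectic forms are proportional on $\Gamma$, so $\Gamma$ dominates both factors or neither. In the first case $h$ and $h'$ are big on $\Gamma$, and in the second the terms in $h^2$ and $h'^2$ vanish. Either way $\int_\Gamma\omega\overline\omega\,hh'>0$. Since $D$ and $D'$ are multiples of $h$ and $h'$, there is a surface in $\Gamma\cap(D\times D')$ on which $\omega$ does not vanish.

Choose a smooth model $\widetilde D\to Y$ of the ruling of $D$, replacing $Y$ by a cover so that it has a section. Let $\ell_Y$ be the restriction of $\ell$ to this section. Define $\widetilde D'\to Y'$ and $P_{Y'}$ likewise. Let $z$ be a zero-cycle of degree zero on $X$. The map $\ell$ on $\widetilde D$ is pulled back from $\ell_Y$. By Lemma~\ref{BS}, the class $\ell^t(z)|_{\widetilde D}$ is therefore the pullback of $\ell_Y^t(z)$. Hence every smooth surface $i\colon\Sigma\to\widetilde D\to X$ satisfies
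\begin{equation}\label{trace}
\ell\big(i_*i^*\ell^t(z)\big)=\deg(\Sigma/Y)\;\ell_Y\ell_Y^t(z).
\end{equation}
The same formula holds for $P$ and $\widetilde D'$.

A cover of the surface found above gives a smooth $\Sigma$ with maps $i,i'$ through $\widetilde D,\widetilde D'$, dominating $Y$ and $Y'$, such that $P\circ i'-4\ell\circ i$ is constant. By Lemma~\ref{BS}, $i'^*P^t(z)=4i^*\ell^t(z)$. Therefore
\[
P\big(i'_*i'^*P^t(z)\big)=16\,\ell\big(i_*i^*\ell^t(z)\big).
\]
Apply \eqref{trace} to $\Sigma$ and to preimages of hyperplane sections of $X$ and $X'$. Using $\ell^t=\ell$, we find a rational number $c$ such that
\[
\phi P^t(z)=c\,\ell\big(h^2\cdot\ell(z)\big)/2d\qquad\text{for all }z.
\]
By Proposition~\ref{inverse}, the right hand side is $c\,\ell(z)$ when $z$ is supported on $D$.

It remains to determine $c$. On transcendental cohomology, $\ell^*$ is the identity, $h'^2/2d$ induces the form $q$, and $P^*$ is twice an isometry. Hence $(\phi P^t)^*=4\ell^*$. As $\omega|_D\ne0$, Lemma~\ref{BS} gives $c=4$.

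\step{IV}{Conclusion.}
Apply $\phi$ to \eqref{two}. By Step~III and \eqref{transfer}, we obtain $2[X,4\ell]=8[X',P]$. By Theorem~\ref{divide} and \eqref{one}, this reads
\[
8[X]=32[X],
\]
contradicting Step~I.

So $X$ contains a constant cycle surface. It also contains a uniruled divisor \cite{CMP}. Together with Voisin's upper bound, this gives $\dim\mathbb S_2(X)=2$ and $\dim\mathbb S_1(X)=3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rho2}]
A nondegenerate quadratic form of rank at least two represents at least four square classes over $\QQ_2$, and at least two over $\QQ_3$. By weak approximation, $X$ has an ample class $h$ such that $q(h)/2$ is not a square in $\QQ_3$ and lies in neither of the square classes of $3$ and $7$ in $\QQ_2$. Theorem~\ref{main} applies to $h$.
\end{proof}

\end{document}
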